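\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\G{\Gamma}
\def\bG{\overline{\Gamma}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cX{{\mathcal X}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\FP{\operatorname{FPdim}}
\def\im{\operatorname{Im}}
\def\tr{\operatorname{tr}}
\def\ev{\mathrm{ev}}
\def\coev{\mathrm{coev}}
\def\rev{\mathrm{rev}}
\def\ot{\otimes}
\def\s{\sigma}
\def\g{\gamma}

\begin{document}

\title[Rigidity of quantum representations]{Rigidity of quantum representations of mapping class groups in large genus}
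\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\cC$ a modular category over $\C$ and $S$ a compact oriented surface with labelled boundary, let $V(S)$ be the associated quantum representation of the mapping class group $\G(S)$. We prove that
\[H^1(\G(S),\End V(S))=0\]
as soon as the genus of $S$ exceeds a bound which depends only on $\cC$. No unitarity or irreducibility is assumed, and the bound is explicit when $\cC$ has a unitary Galois conjugate. We also prove homological stability, in all degrees, with coefficients in the quantum representations of any anomaly-free modular category.
\end{abstract}

\maketitle

\section{Introduction}
Let $S=S_g^n$ be a compact connected oriented surface of genus $g$ with $n$ boundary components, and let $\G(S)$ be its mapping class group relative to the boundary. Fix a modular category $\cC$ over $\C$ and label the boundary components by objects of $\cC$. The Reshetikhin--Turaev construction then gives a finite dimensional projective representation $V(S)$ of $\G(S)$, called a \emph{quantum representation}. We say that $V(S)$ is \emph{rigid} if $H^1(\G(S),\End V(S))=0$. In this case, all nearby projective representations are conjugate to it.

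Quantum representations are expected to be rigid for $g\geq 3$ (cf.\ \cite[Section~1.2]{G2} and, for general local systems on moduli spaces of curves, \cite{Litt}). By Ocneanu rigidity, $\cC$ itself has no deformations (cf.\ \cite{ENO}). This does not settle the question, since a deformation of a single $V(S)$ need not come from one of $\cC$.

Godfard proved rigidity for the $\mathrm{SO}(3)$ theory of level $5$ in \cite{G1}. In \cite{G4}, he proved it for the $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ theories of prime level and closed surfaces of genus $\geq 7$. For the Drinfeld double of a finite group, the question concerns first Betti numbers of congruence subgroups, and related results in large genus are due to Landesman and Litt (cf.\ \cite{LL}). Property~(T) for $\G(S)$ implies rigidity for representations with a unitary Galois conjugate, but not for the others.

In this paper, we solve the problem in large genus for all modular categories:

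\begin{maintheorem}\label{A}
For every modular category $\cC$, there is a number $g_0(\cC)$ such that $V(S_g^n)$ is rigid for all $g\geq g_0(\cC)$, all $n\geq 0$ and all boundary labels. Moreover:
\begin{enumerate}
\item If $\cC$ has a unitary Galois conjugate, we can take $g_0(\cC)=4\FP(\cC)^2+2$.
\item If $\cC$ is an $\mathrm{SO}(3)$ category of prime level $\geq 5$, we can take $g_0(\cC)=6$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
We prove nothing in the range $3\leq g<g_0(\cC)$, and in general our bound is not effective. A bound independent of $\cC$, applied to doubles of finite groups, would show that in large genus every congruence subgroup has finite abelianization.
\end{remark}

The strategy has a parallel in Boggi's work on automorphisms of procongruence mapping class groups \cite{Boggi}. He shows that cutting a surface along nonseparating curves loses no information on outer automorphisms. He then derives the low genus cases from genus $0$ by means of hyperelliptic surfaces, and the general case from subsurfaces of low genus. We make a similar reduction to genus $0$ for first order deformations of representations.

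Here, cutting along a nonseparating curve is dual to the \emph{stabilization map} $U$. This attaches a one-holed torus carrying the vector of the empty solid torus. The first step is to show that, in large genus, $U$ is surjective on coinvariants (cf.\ Theorem~\ref{finite}). The second step is a statement which is uniform in $\cC$:

\begin{maintheorem}\label{B}
Let $\cC$ be an anomaly-free modular category. For all $g\geq 0$, $n\geq 1$ and all boundary labels, the following map is zero:
\[U^3\colon H_1(\G(S_g^n),V(S_g^n))\to H_1(\G(S_{g+3}^n),V(S_{g+3}^n)).\]
\end{maintheorem}

This applies to $\End V(S)$, which is a quantum representation of the anomaly-free category $\cC\boxtimes\cC^\rev$. For the four-holed sphere, Theorem~\ref{B} follows from the pentagon and hexagon relations. The one-holed torus is reduced to that case by means of a pentagon on a hyperelliptic surface of genus $2$. The connectedness of the pants graph then gives the general case.

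The use of harmonic forms to make cocycles compatible with gluing is due to Godfard (cf.\ \cite{G4}), and we depend on his semisimplicity theorem \cite{G3}. The computation in genus $0$ is a variant of the averaging argument behind Ocneanu rigidity. The new point is that averaging is performed by attaching handles, so that we need not know how $V(S)$ decomposes.

\subsection{Applications to homological stability}
The first step has a consequence in all degrees:

\begin{maintheorem}\label{C}
Let $\cC$ be an anomaly-free modular category and $k\geq 0$. For all sufficiently large $g$ and every boundary label, stabilization is an isomorphism:
\[U\colon H_k(\G(S_g^1),V(S_g^1))\xrightarrow{\ \sim\ } H_k(\G(S_{g+1}^1),V(S_{g+1}^1)).\]
\end{maintheorem}

For finite Galois covers of surfaces, the corresponding results are due to Dunfield and Thurston in degree $0$ (cf.\ \cite{DT}) and to Putman in general (cf.\ \cite{Putman}). The stable homology vanishes for $k=1$ by Theorem~\ref{B}. We do not compute it in other degrees.

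\section{Notations, definitions and preliminary results}
\subsection{Modular categories}
We refer to \cite{BK}, \cite{EGNO} and \cite{Turaev}. A modular category $\cC$ is always semisimple, strict and defined over $\C$. We denote by $c$ its braiding and by $I$ a set of representatives of its simple objects. For $a\in I$, let $d_a$ be the dimension and $\theta_a$ the twist. By Vafa's theorem, there is an $r\geq 1$ such that $\theta_a^r=1$ for all $a$.

We call $\cC$ \emph{anomaly-free} if $\sum_a\theta_ad_a^2=\sum_a\theta_a^{-1}d_a^2$. This number is then denoted by $D$, and $D^2=\dim\cC$. Unless otherwise stated, $\cC$ is anomaly-free in what follows.

\subsection{Quantum representations}\label{MF}
Boundary circles are parameterized. In a \emph{labelled surface}, each of them is either incoming or outgoing and carries an object of $\cC$. An incoming label $X$ amounts to an outgoing label $X^*$. The space $V(S)$ is functorial for label preserving diffeomorphisms, additive in each label and multiplicative for disjoint unions. It does not change when a hole labelled by $1$ is filled in.

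Vectors are represented by ribbon graphs in handlebodies. If $S_\s$ is obtained by cutting $S$ along a multicurve $\s$, concatenation of ribbon graphs gives an equivariant \emph{factorization} isomorphism:
\[\bigoplus_{a\colon\s\to I}V(S_\s,a)\cong V(S).\]
The Dehn twist $\tau_\g$, for $\g\in\s$, acts on the summand indexed by $a$ as $\theta_{a(\g)}^{\pm 1}$.

Let $D_n$ be a disc with $n$ incoming holes labelled by $X_1,\ldots,X_n$ and outgoing label $Y$. Then $V(D_n)=\Hom(X_1\ot\cdots\ot X_n,Y)$. Gluing of discs is composition of morphisms, and the standard half twist $\s_i$ acts by precomposition with the inverse braiding.

\subsection{The coend}\label{coend}
For the following facts, cf.\ \cite{KL}. Let $L=\bigoplus_{a\in I}a^*\ot a$. There is a natural transformation $\delta_X\colon X\to X\ot L$ such that $f\mapsto((1\ot f)\delta_X)_X$ identifies $\Hom(L,Y)$ with the space of natural transformations $X\to X\ot Y$. The object $L$ is a Hopf algebra. Its unit $\eta$ is the inclusion of the summand $a=1$, and its product $\nabla$ and coproduct $\Delta$ are defined by:
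\begin{equation}\label{hopf}
\delta_{X\ot Y}=(1\ot\nabla)(1\ot c_{L,Y}\ot 1)(\delta_X\ot\delta_Y),\qquad(\delta_X\ot 1)\delta_X=(1\ot\Delta)\delta_X.
\end{equation}

Put $\G_g:=\G(S_g^1)$. For an incoming label $Y$, we have $V(S_g^1)=\Hom(Y,L^{\ot g})$, and $\G_g$ acts through automorphisms of $L^{\ot g}$. These actions are compatible with boundary connected sums. The following automorphisms are induced by mapping classes:
\begin{enumerate}
\item[(a)] the braidings of the factors of $L^{\ot g}$;
\item[(b)] $(\nabla\ot 1)(1\ot\Delta)$ on $L^{\ot 2}$;
\item[(c)] $(1\ot\nabla)(\delta_{L^{\ot h}}\ot 1)$ on $L^{\ot h}\ot L$;
\item[(d)] the modular transformation of $L$, which sends $\eta$ to $D^{-1}\sum_ad_a[a]$. Here $[a]$ is the solid torus with core labelled by $a$.
\end{enumerate}
The first three come from diffeomorphisms of handlebodies (cf.\ \cite{HM}). They are, respectively, a braiding of handles, a handle slide, and the slide of the first $h$ handles over the last one.

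\subsection{Powers of Dehn twists}
Let $\bG(S)$ be the quotient of $\G(S)$ by the $r$-th powers of all Dehn twists, boundary twists included. It acts on $V(S)$. For a labelled surface $S$, we put:
\[h_i(S):=H_i(\bG(S),V(S)),\qquad i=0,1.\]

For $S$ connected with $\chi(S)<0$, the group $\bG(S)$ is the fundamental group of a smooth proper DM stack $\cX(S)$ of $r$-twisted stable curves. Thus, $V(S)$ is a local system on $\cX(S)$. Gluing of surfaces is induced by algebraic morphisms of these stacks, and factorization describes the pullbacks of the local systems (cf.\ \cite[Sections~1.1 and 2]{G2}).

\begin{theorem}[Godfard \cite{G3}]\label{semisimple}
The representation $V(S)$ is semisimple for every labelled surface $S$.
\end{theorem}

\begin{lemma}\label{comparison}
For $S$ connected of genus $\geq 3$, the map $H_1(\G(S),V(S))\to h_1(S)$ is an isomorphism.
\end{lemma}

\begin{proof}
By duality, it is enough to show that every cocycle $\kappa\colon\G(S)\to V(S)^*$ vanishes on each $\tau_\g^r$. Cut $S$ along $\g$ and choose a component $S'$ of genus $\geq 2$. The element $\tau_\g^r$ is central in $\G(S')$ and acts trivially, so $\kappa(\tau_\g^r)$ is $\G(S')$-invariant. By factorization and Theorem~\ref{semisimple}, there is an equivariant projection of $V(S)^*$ onto the $\G(S')$-invariants. Its composition with $\kappa$ is a homomorphism from $\G(S')$ to a vector space. This is zero, because $\G(S')$ has finite abelianization (cf.\ \cite[Chapter~5]{FM}).
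\end{proof}

\subsection{The stabilization map}\label{stab}
If $S$ is obtained by gluing $S'$ and $S''$, the cross product and factorization give maps $h_i(S')\ot h_0(S'')\to h_i(S)$, which we write $z\ot y\mapsto z\cdot y$. We allow two boundary circles of $S'$ to be glued to each other.

Let $S$ be connected and let $S^\circ$ be the complement of an open disc, with the new boundary circle labelled by $1$. The kernel $K$ of $\bG(S^\circ)\to\bG(S)$ is the image of the disc pushing subgroup. It is therefore generated by products of commuting Dehn twists, which have finite order in $\bG(S^\circ)$. Since $K$ acts trivially on $V(S^\circ)=V(S)$, we get $H_1(K,V(S))=0$. Hence, $h_i(S^\circ)\to h_i(S)$ is an isomorphism for $i=0,1$.

\begin{definition}
Let $S^+$ be obtained by gluing $S_1^1$ to the new boundary circle of $S^\circ$. The \emph{stabilization map} $U\colon h_i(S)\cong h_i(S^\circ)\to h_i(S^+)$ is given by $z\mapsto z\cdot[\eta]$.
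\end{definition}

All discs in $S$ are isotopic, so $U$ does not depend on the chosen one. In particular, when the glued surface is connected, there holds:
\begin{equation}\label{move}
U(z\cdot y)=(Uz)\cdot y=z\cdot(Uy),
\end{equation}
whichever component of $S'$ or $S''$ receives the handle. A disc close to the boundary shows that $U$ is induced by the boundary connected sum with $S_1^1$ and the map $v\mapsto v\ot\eta$. This last description defines $U$ on $H_k(\G(S),V(S))$ in Theorems~\ref{B} and~\ref{C}.

\subsection{Periods on the pants graph}
Let us observe that:
\[H^1\big(\bG(S),\Hom(V(S),h_1(S))\big)=\End(h_1(S)).\]

\begin{proposition}\label{periods}
To every pair $P,P'$ of pants decompositions of a connected labelled surface $S$ with $\chi(S)<0$, we can assign a linear map $p_S(P,P')\colon V(S)\to h_1(S)$ so that:
\begin{enumerate}
\item $p_S(P,P')+p_S(P',P'')=p_S(P,P'')$, and $p_S$ is natural for diffeomorphisms of labelled surfaces.
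\item The cocycle $f\mapsto p_S(P,fP)$ represents the identity of $h_1(S)$.
\item Let $S'$ be a component of the surface obtained by cutting $S$ along a multicurve contained in $P\cap P'$, and let $S''$ be the union of the other components. If $P$ and $P'$ agree on $S''$, then, for $v'\in V(S')$ and $v''\in V(S'')$ with matching labels:
\[p_S(P,P')(v'\ot v'')=p_{S'}(P|_{S'},P'|_{S'})(v')\cdot[v''].\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use Simpson's Hodge theory \cite[Sections~1 and 2]{Simpson}; for its use on these stacks, cf.\ \cite{G2} and \cite{G3}. A harmonic metric on a semisimple local system splits the flat connection into two operators $D'$ and $D''$. They do not depend on the metric, and they commute with morphisms of semisimple local systems and with holomorphic pullbacks. Every class of degree one has a unique representative killed by both operators, namely the harmonic one. Therefore, harmonic $1$-forms are preserved by such morphisms and pullbacks.

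Let $\alpha_S$ be the harmonic $1$-form on $\cX(S)$, with values in $\Hom(V(S),h_1(S))$, which represents the identity. Pinching the curves of $P$ determines a point $x_P$ of the universal cover of $\cX(S)$. We define $p_S(P,P')$ to be the integral of $\alpha_S$ from $x_P$ to $x_{P'}$. The first two items are then clear.

For the third, let $q\colon\cX(S')\to\cX(S)$ attach the maximally degenerate curve determined by $P|_{S''}$. Let $j\colon h_1(S')\to h_1(S)$ be the map $z\mapsto z\cdot[v'']$. The forms $(q^*\alpha_S)(-\ot v'')$ and $j\circ\alpha_{S'}$ are harmonic, and both represent $j\in H^1\big(\cX(S'),\Hom(V(S'),h_1(S))\big)$. Hence, they are equal.
\end{proof}

By the second item, the values of $p_S$ span $h_1(S)$. Any two pants decompositions are joined by elementary moves, each supported in a four-holed sphere or in a one-holed torus (cf.\ \cite{HLS}). So, we get:

\begin{corollary}\label{generation}
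The space $h_1(S)$ is spanned by the classes $z\cdot y$, with $z\in h_1(S')$ and $y\in h_0(S'')$, where $S'\cong S_0^4$ or $S_1^1$.
\end{corollary}

\section{The algebra of coinvariants}
Let $R_g\in\cC$ be the object of coinvariants of $\G_g$ on $L^{\ot g}$, and let $R:=\bigoplus_{g\geq 0}R_g$, an ind-object of $\cC$. Boundary connected sum makes $R$ a graded algebra generated by $R_1$. By item~(a) of Section~\ref{coend}, it is commutative: its product $\mu$ satisfies $\mu\circ c=\mu$. The map $U$ is multiplication by the class of $\eta$.

\begin{theorem}\label{finite}
There is an integer $N\geq 1$ such that $R_g=UR_{g-1}$ for all $g>N$.
\end{theorem}

We denote by $N(\cC)$ the least such integer. Every connected surface contains a one-holed subsurface of the same genus. Factorization along its boundary then gives:

\begin{corollary}\label{divisible}
If $S$ is connected of genus $g\geq N(\cC)$, every element of $h_0(S)$ is in the image of $U^{g-N(\cC)}$.
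\end{corollary}

\subsection{Preliminary lemmas}
Let us assume that Theorem~\ref{finite} is false. Since $R$ is generated in degree one, the ideal $UR$ then contains no $R_n$. Each $R_n$ has finite length. So, by Zorn's lemma, there is an ideal $J\supseteq UR$, not necessarily graded, which is maximal among those containing no $R_n$.

Put $B:=R/J$ and let $B_n\neq 0$ be the image of $R_n$. Then $B_nB_k=B_{n+k}$, and every nonzero ideal of $B$ contains some $B_n$. In particular, $B$ has no nonzero nilpotent ideal. For $f\colon X\to B$ and $f'\colon Y\to B$, we write $ff':=\mu(f\ot f')$.

\begin{lemma}\label{disjoint}
We have $\Hom(1,B)=\C$. For all $X,Y\in\cC$, the product map $\Hom(X,B)\ot\Hom(Y,B)\to\Hom(X\ot Y,B)$ is injective.
\end{lemma}

\begin{proof}
Call a right $B$-module \emph{torsion} if each of its subobjects of finite length is annihilated by some $B_n$. Torsion modules form a Serre subcategory, preserved by the exact functors $X\ot-$. Let $\mathcal Q$ be the quotient category.

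By commutativity, the submodules of $B$ are its ideals. Hence, $B$ has no nonzero torsion submodule and all its proper quotients are torsion. It follows that $B$ is simple in $\mathcal Q$, and that:
\[\End_{\mathcal Q}(B)=\varinjlim_n\Hom_B(B_nB,B).\]
Each term embeds in $\Hom(B_n,B)$. So this division algebra has at most countable dimension over $\C$, and therefore equals $\C$.

For $f\colon X\to B$, let $\hat f:=\mu(f\ot 1)\colon X\ot B\to B$. If $\hat f$ vanishes in $\mathcal Q$, its image is torsion and so $f=0$. For $X=1$, this proves the first claim.

Let now $f'_1,\ldots,f'_n\colon Y\to B$ be linearly independent. The morphism $(\hat f'_i)_i\colon Y\ot B\to B^{\oplus n}$ is an epimorphism in $\mathcal Q$, since otherwise a nonzero map from its cokernel to $B$ would give a linear relation. If $\sum f_if'_i=0$, then $\sum\hat f_i\circ(1_X\ot\hat f'_i)=0$. Thus, all $\hat f_i$ vanish in $\mathcal Q$ and all $f_i$ are zero.
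\end{proof}

\begin{lemma}\label{etale}
The algebra $B$ has finite length. Its modules in $\cC$ form a fusion category $\cC_B$, and $F\colon X\mapsto X\ot B$ is a tensor functor.
\end{lemma}

\begin{proof}
We compare factorial and exponential growth, as in \cite{Deligne}. Let $f_1,\ldots,f_n\colon X\to B$ be linearly independent. By Lemma~\ref{disjoint}, the $n!$ products obtained by permuting the factors of $f_1\cdots f_n$ are linearly independent. By commutativity, each of them is the composition of $f_1\cdots f_n$ with a braid. Hence:
\[n!\leq\dim\End(X^{\ot n})\leq\FP(X)^{2n}.\]
This bounds $n$, so $B\in\cC$.

An algebra in a finite tensor category which has no nonzero nilpotent ideal is exact (cf.\ \cite{CST}). Since $\cC$ is semisimple, so is $\cC_B$. Thus, $B$ is a connected \'etale algebra, and the conclusion follows from \cite[Sections~2 and 3]{DMNO}.
\end{proof}

\subsection{Proof of Theorem~\ref{finite}}
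We identify morphisms $FX\to FX'$ with morphisms $X\to X'\ot B$ in $\cC$. Composition is then given by $(1\ot\mu)(f'\ot 1)f$. The tensor product of $f\colon FX\to FX'$ and $f'\colon FY\to FY'$ is $(1\ot\mu)(1\ot c_{B,Y'}\ot 1)(f\ot f')$.

Let $w_n\colon L^{\ot n}\to B$ be the natural map, which is $\G_n$-invariant, and put:
\[\pi_X:=(1\ot w_1)\delta_X\in\End(FX).\]
Since $w_1\neq 0$, we have $\pi_X\neq 0$ for some $X$.

Let $\delta':=(1\ot c_{L,Y}\ot 1)(\delta_X\ot\delta_Y)$. By~(\ref{hopf}), the following identities hold in $\cC_B$:
\[\pi_X\ot\pi_Y=(1\ot w_2)\delta',\qquad\pi_{X\ot Y}\circ(1\ot\pi_Y)=\big(1\ot w_2(\nabla\ot 1)(1\ot\Delta)\big)\delta'.\]
The right hand sides are equal by item~(b) of Section~\ref{coend}. Therefore:
\begin{equation}\label{images}
\im\pi_X\ot\im\pi_Y\subseteq\im\pi_{X\ot Y}.
\end{equation}

Next, let $f\colon FX\to F1$ be any morphism. As a map $X\to B$, it is a finite sum $\sum_hw_h\circ f_h$, with $f_h\colon X\to L^{\ot h}$. By the naturality of $\delta$, item~(c) of Section~\ref{coend} and the inclusion $UR\subseteq J$, we have:
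\[f\circ\pi_X=\sum_hw_{h+1}\circ\delta_{L^{\ot h}}\circ f_h=\sum_hw_{h+1}\circ(f_h\ot\eta)=0.\]
Hence, no $\im\pi_X$ contains the unit object of $\cC_B$. But, in a fusion category, some positive tensor power of any nonzero object contains the unit (cf.\ \cite[Section~3.7]{EGNO}). This contradicts~(\ref{images}) and proves the theorem.\qed

\subsection{Explicit bounds}
Galois conjugation does not change $N(\cC)$. In the unitary case, we have an operator version of the pigeonhole principle:

\begin{proposition}\label{unitary}
If $\cC$ is unitary, then $N(\cC)\leq\dim\cC$.
\end{proposition}

\begin{proof}
Cut $S_g^1$ along the meridians of its $g$ handles, with labels $x_1,\ldots,x_g$, and put $X:=x_1\ot\cdots\ot x_g$. The corresponding summand of $V(S_g^1)$ is $\Hom(Y,X\ot X^*)$. For $0\leq i<j\leq g$, let $e_{ij}\in\End(X)$ be the projection onto the unit isotypic component of $x_{i+1}\ot\cdots\ot x_j$.

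A vector in the image of $e_{ij}\ot 1$ has label $1$ on the curve which surrounds the holes $i+1,\ldots,j$. This curve is nonseparating, so a mapping class takes it to the last meridian. Hence, the class of such a vector is in the image of $U$. It is then enough to prove that $E:=\sum_{i<j}e_{ij}$ is invertible for $g+1>\dim\cC$.

For $a\in I$, let $T_{a,j}\in\End(a\ot X)$ be the double braiding of $a$ with $x_1\ot\cdots\ot x_j$. It is unitary. For $i<j$, the partial trace $\tr_a(T_{a,i}^*T_{a,j})$ is a loop labelled by $a$ around the strands $i+1,\ldots,j$. By modularity, $\sum_ad_a\tr_a(T_{a,i}^*T_{a,j})=\dim\cC\cdot e_{ij}$. Put $T_a:=\sum_{j=0}^gT_{a,j}$. Then:
\[\dim\cC\cdot(g+1+2E)=\sum_ad_a\tr_a(T_a^*T_a)\geq(g+1)^2,\]
because all terms are positive and the term $a=1$ equals $(g+1)^2$. So, $E$ is positive definite for $g+1>\dim\cC$.
\end{proof}

\begin{proposition}\label{SO3}
If $\cC=\cC_0\boxtimes\cC_0^\rev$, where $\cC_0$ is an $\mathrm{SO}(3)$ category of prime level $\geq 5$, then $N(\cC)=1$.
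\end{proposition}

\begin{proof}
Let $W_g(a)$ be the quantum representation of $\cC_0$ for $S_g^1$ with simple label $a$. For $g\geq 1$, it is nonzero and irreducible (cf.\ \cite{GM}). Let $e$ be the projection onto the vectors with label $1$ on the last meridian. It is a polynomial in the Dehn twist about this curve, since the unit is the only simple object of $\cC_0$ with trivial twist.

An invariant functional on $W_g(a)\ot W_g(b)^*$ is an intertwiner $T\colon W_g(a)\to W_g(b)$. If it vanishes on the image of $U$, then $Te=eTe=0$. For $g\geq 2$, we have $eW_g(a)\cong W_{g-1}(a)\neq 0$, so that $T=0$ by irreducibility.
\end{proof}

\section{Stabilization in degree one}
In this section, we prove:

\begin{theorem}\label{kill}
For all boundary labels, we have $U^2h_1(S_0^4)=0$ and $U^3h_1(S_1^1)=0$.
\end{theorem}

\subsection{A universal commutative algebra}
A system of invariant vectors compatible with gluing defines a commutative Frobenius algebra (cf.\ \cite{FS}). We need a universal version of this construction which also records the spaces $h_1$.

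Let $\cE$ be the category whose objects are finite sequences $\mathbf a$ of elements of $I$, with morphisms:
\[\cE(\mathbf a,\mathbf b):=\bigoplus_S\big(h_0(S)\oplus h_1(S)\big).\]
Here $S$ runs over the diffeomorphism classes of labelled cobordisms from $\mathbf a$ to $\mathbf b$ in which every component has an outgoing circle. Composition is given by gluing and the tensor product by disjoint union, where products of two classes of degree one are set equal to zero. This makes $\cE$ a symmetric monoidal category.

Let $\cD$ be the category of finite direct sums of pairs $X\boxtimes\mathbf a$, with $X\in\cC$ and $\mathbf a\in\cE$, where:
\[\cD(X\boxtimes\mathbf a,Y\boxtimes\mathbf b):=\Hom_\cC(Y,X)\ot\cE(\mathbf a,\mathbf b).\]
The inverse braiding of $\cC$ and the symmetry of $\cE$ define a braiding on $\cD$, again denoted by $c$. Put $A:=\bigoplus_{a\in I}a\boxtimes(a)$. For $b$ simple, $\Hom(b,X)$ is dual to $\Hom(X,b)$. Therefore:
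\begin{equation}\label{cochains}
\cD(A^{\ot n},A)=\bigoplus_{\mathbf a\in I^n,\,b\in I}\Hom\big(V(D_n),\cE(\mathbf a,b)\big),
\end{equation}
where $D_n$ carries the labels $\mathbf a$ and $b$.

Under this identification, composition corresponds to factorization: $\chi\circ(1\ot\chi'\ot 1)$ sends the glued vector $v\ot v'$ to $\chi(v)\cdot\chi'(v')$. A braid $\s$, regarded as a diffeomorphism of $D_n$, acts on the right hand side of~(\ref{cochains}). By Section~\ref{MF}, this action is $\s\cdot\chi=\chi\circ\s^{-1}$.

Let $m\colon A\ot A\to A$ be given by the projections $V(D_2)\to h_0(D_2)$. These are invariant under diffeomorphisms, so $mc=m$. Both $m(m\ot 1)$ and $m(1\ot m)$ are given by the projections $V(D_3)\to h_0(D_3)$, so $m$ is associative. Let $u\colon 1\to A$ be the class $[\eta]\in h_0(S_1^1)$. On connected cobordisms, the operation $\chi\mapsto u\chi:=m(u\ot\chi)$ is the stabilization $U$.

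\begin{lemma}\label{casimir}
There is a morphism $e\colon 1\to A\ot A$ of degree zero such that $me=u$ and $(1\ot m)(e\ot 1)=(m\ot 1)(1\ot e)$.
\end{lemma}

\begin{proof}
Put $e:=D^{-1}\sum_ad_a\,\ev_a\ot[\coev_a]$. Here $\ev_a\colon a\ot a^*\to 1$, and $\coev_a\colon 1\to a\ot a^*$ is regarded as a vector of the annulus with two outgoing circles. Then $me$ is the class of $D^{-1}\sum_ad_a[a]$ in $h_0(S_1^1)$. By item~(d) of Section~\ref{coend}, this is $u$.

Both sides of the second identity are supported on a pair of pants with incoming label $x$ and outgoing labels $a,b$. Choose dual bases $\nu_i\colon a^*\ot x\to b$ and $\nu^i\colon b\to a^*\ot x$, so that $\nu_i\nu^j=\delta_{ij}1_b$. Put:
\[f_i:=(1\ot\nu_i)(\coev_a\ot 1)\colon x\to a\ot b,\qquad f^i:=(\ev_a\ot 1)(1\ot\nu^i)\colon a\ot b\to x.\]
The corresponding component of the left hand side is $D^{-1}d_a\sum_if^i\ot[f_i]$, and $\tr(f^if_j)=d_b\delta_{ij}$. So, this component is the class of $D^{-1}d_ad_b$ times the canonical element of the trace pairing between $\Hom(a\ot b,x)$ and $\Hom(x,a\ot b)$. The mirror computation gives the same value for the right hand side.
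\end{proof}

We will use variables $x,y,z$ for the tensor factors, juxtaposition for $m$, and write $e=e'\ot e''$. Whenever $x$ has changed place with another factor, it is understood that it has been carried there by $c$. The lemma then reads:
\begin{equation}\label{central}
e'e''=u,\qquad e'\ot e''x=xe'\ot e''.
\end{equation}

\subsection{Proof of Theorem~\ref{kill} in genus $0$}
A bracketing of $n$ letters determines a pants decomposition of $D_n$. Let $P_0=(12)3$ and $P_1=1(23)$. By~(\ref{cochains}), the periods $p(P_0,P_1)$, for all labels, form a morphism $\phi\colon A^{\ot 3}\to A$ of degree one.

\smallskip\noindent
\emph{The pentagon.} The periods between the five bracketings of four letters add up to zero. By the third item of Proposition~\ref{periods}, this gives:
\[t\,\phi(x,y,z)-\phi(tx,y,z)+\phi(t,xy,z)-\phi(t,x,yz)+\phi(t,x,y)z=0.\]
Put $\psi(x,y):=e'\phi(e'',x,y)$. Substitute $e''$ for $t$ and multiply by $e'$ on the left. By~(\ref{central}), we get:
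\begin{equation}\label{coboundary}
u\phi(x,y,z)=x\psi(y,z)-\psi(xy,z)+\psi(x,yz)-\psi(x,y)z.
\end{equation}

\noindent
\emph{The hexagon.} We have $\s_1P_0=P_0$, $\s_2P_1=P_1$ and $\s_1P_1=\s_2^{-1}P_0$. Therefore:
\[\phi=p(P_0,\s_1P_1)+p(\s_2^{-1}P_0,P_1)=\phi\circ\s_1^{-1}+\phi\circ\s_2.\]
After composing with $\s_1$, this becomes $\phi(x,y,z)-\phi(y,x,z)+\phi(y,z,x)=0$. Multiply by $u$ and apply~(\ref{coboundary}) to the three terms. Six of the twelve resulting terms cancel by the commutativity of $m$ and the naturality of $c$. The others say that $\beta:=\psi-\psi\circ c$ satisfies:
\[\beta(x,yz)=\beta(x,y)z+y\beta(x,z).\]

Put $\lambda(x):=e'\beta(x,e'')$. By the last identity, $e'\beta(x,e''z)=\lambda(x)z+u\beta(x,z)$. By~(\ref{central}), the same expression equals $z\lambda(x)=\lambda(x)z$. Hence $u\beta=0$, that is to say, $u\psi=u\psi\circ c$.

\smallskip\noindent
\emph{Conclusion.} Let us define:
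\[\psi_0:=u\big(\psi(xy,z)+\psi(x,y)z\big),\qquad\psi_1:=u\big(x\psi(y,z)+\psi(x,yz)\big).\]
We have shown that $u^2\phi=\psi_1-\psi_0$, $\s_1\cdot\psi_0=\psi_0$ and $\s_2\cdot\psi_1=\psi_1$. The cocycle $\s\mapsto u^2p(P_0,\s P_0)$ on the braid group vanishes on $\s_1$. On $\s_2$, it takes the value:
\[u^2(\phi-\s_2\cdot\phi)=\s_2\cdot\psi_0-\psi_0.\]
So, it is the coboundary of $\psi_0$.

Let us now fix simple labels on $D_3=S_0^4$. If a boundary twist acts by a nontrivial scalar, then $h_1(D_3)=0$. Otherwise, both the cocycle and the coboundary vanish on the boundary twists. These twists and the pure braids generate $\G(D_3)$. By the second item of Proposition~\ref{periods}, the class of the cocycle is the linear map $U^2$ on $h_1(D_3)$, which is therefore zero.\qed

\subsection{Proof of Theorem~\ref{kill} in genus $1$}
We realize $S=S_2^1$ as the double cover of a disc branched at the vertices of a convex pentagon. The sides of the pentagon lift to simple closed curves $\g_i$, for $i\in\mathbb Z/5$. Consecutive curves meet once and the others are disjoint. Let $Z\subseteq h_1(S)$ be the span of the classes $z\cdot y$ with $z\in h_1(S_0^4)$. By the genus $0$ case and~(\ref{move}), we have $U^2Z=0$.

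Two curves $\g,\g'$ which meet once have a one-holed torus as regular neighborhood. Let $s(\g,\g')\colon V(S)\to h_1(S)$ be the period of the elementary move from $\g$ to $\g'$ in this torus. By the third item of Proposition~\ref{periods}, it does not depend on the pants decomposition chosen outside the torus. Put $s_i:=s(\g_i,\g_{i+1})$.

A regular neighborhood $T$ of $\g_1\cup\g_2\cup\g_3$ is a two-holed torus, and its complement is a pair of pants. Let $\epsilon$ and $\epsilon'$ be the boundaries of the neighborhoods of $\g_1\cup\g_2$ and $\g_2\cup\g_3$. Consider the following cycle of pants decompositions of $T$, a form of the hexagon relation of \cite{HLS}:
\[\{\g_1,\epsilon\}\to\{\g_2,\epsilon\}\to\{\g_2,\epsilon'\}\to\{\g_3,\epsilon'\}\to\{\g_3,\g_1\}\to\{\g_1,\epsilon\}.\]
The first and the third steps have periods $s_1$ and $s_2$. Each of the other steps fixes a nonseparating curve, whose complement in $T$ is a four-holed sphere. So, its period takes values in $Z$. It follows that $s_1+s_2\equiv 0$ modulo $Z$. In the same way, $s_i+s_{i+1}\equiv 0$ for all $i$. Since the pentagon has an odd number of sides, $s_1$ takes values in $Z$.

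Let $T_1$ be the neighborhood of $\g_1\cup\g_2$, with the same label as $S$. Then $S$ is the boundary connected sum of $T_1$ and a one-holed torus. For $v\in V(T_1)$, we have:
\[U\big(p_{T_1}(\g_1,\g_2)(v)\big)=s_1(v\ot\eta)\in Z.\]
The pants graph of $T_1$ is connected, and $\G(T_1)$ acts transitively on its oriented edges. Hence, the values of $p_{T_1}(\g_1,\g_2)$ span $h_1(T_1)$. We conclude that $Uh_1(T_1)\subseteq Z$, and then that $U^3h_1(T_1)=0$.\qed

\subsection{Proof of Theorem~\ref{B}}
For $\chi(S_g^n)<0$, Corollary~\ref{generation}, Theorem~\ref{kill} and~(\ref{move}) give $U^3h_1(S_g^n)=0$. For the disc and the annulus, $\bG$ is finite and $h_1=0$. Since $g+3\geq 3$, the conclusion follows from Lemma~\ref{comparison}.\qed

\section{Rigidity of quantum representations}
We will deduce Theorem~\ref{A} from a more general statement:

\begin{theorem}\label{vanishing}
Let $\cC$ be an anomaly-free modular category. For every connected labelled surface $S$ of genus $g\geq 4N(\cC)+2$, we have $H_1(\G(S),V(S))=0$.
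\end{theorem}

\begin{proof}
Put $N:=N(\cC)\geq 1$. By Lemma~\ref{comparison} and Corollary~\ref{generation}, it is enough to prove that $z\cdot y=0$ for $z\in h_1(S')$ and $y\in h_0(S'')$, where $S'\cong S_0^4$ or $S_1^1$.

Let $S'\cong S_0^4$, and let $g_1,\ldots,g_k$ be the genera of the components of $S''$. The dual graph of the decomposition is connected, with $k+1$ vertices and at most four edges. Hence $k\leq 4$ and $\sum g_i\geq g-4+k$. It follows that:
\[\sum_i\max(g_i-N,0)\geq g-4-k(N-1)\geq g-4N\geq 2.\]
By Corollary~\ref{divisible}, we can write $y=U^2y'$, where the two handles may lie in different components. By~(\ref{move}) and Theorem~\ref{kill}, we have $z\cdot y=(U^2z)\cdot y'=0$.

If $S'\cong S_1^1$, then $S''$ is connected of genus $g-1\geq N+3$. So $y=U^3y'$, and $z\cdot y=(U^3z)\cdot y'=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Let now $\cC$ be any modular category, and let $X_i$ be the labels of $S$. The category $\cC':=\cC\boxtimes\cC^\rev$ is anomaly-free. Its quantum representation for the labels $X_i\boxtimes X_i^*$ is $V(S)\ot V(S)^*=\End V(S)$. This representation is self-dual, so its first cohomology is dual to its first homology. By Theorem~\ref{vanishing}, we can then take $g_0(\cC)=4N(\cC')+2$.

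If $\cC$ has a unitary Galois conjugate, then $\cC'$ has one of dimension $\FP(\cC)^2$. The two explicit bounds thus follow from Propositions~\ref{unitary} and~\ref{SO3}.\qed

\section{Homological stability}
In this section, $\cC$ is again anomaly-free. We follow the method of Ellenberg, Venkatesh and Westerland \cite{EVW}, with Theorem~\ref{finite} in place of their description of the ring of components.

Let $M_q:=\bigoplus_gH_q(\G_g,L^{\ot g})$. This is a graded $R$-bimodule, and $M_0=R$. Its homogeneous components have finite length, because $\G_g$ has a finite classifying space. Left and right multiplication by the class of $\eta$ differ by a braiding of handles, so both are equal to $U$. On a finitely generated graded $\C[U]$-module, $U$ is bijective in large degrees. Therefore, Theorem~\ref{C} follows from:

\begin{proposition}
For every $k\geq 0$, the $\C[U]$-module $M_k$ is finitely generated.
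\end{proposition}

\begin{proof}
The case $k=0$ is Theorem~\ref{finite}. We proceed by induction on $k$.

There is a semi-simplicial $\G_g$-set whose set of $(p-1)$-simplices is $\G_g/\G_{g-p}$, with face maps given by braidings of handles. Its connectivity tends to infinity with $g$ (cf.\ \cite{HV} and \cite[Section~5.6]{RWW}). The associated augmented spectral sequence, with coefficients in $L^{\ot g}$ and summed over $g$, has:
\[E^1_{p,q}=M_q\ot L^{\ot p},\qquad d^1=\sum_{i=1}^p(-1)^{i-1}\partial_i.\]
Here $\partial_i$ braids the $i$-th factor of $L^{\ot p}$ to the first position and then applies the multiplication $M_q\ot L\to M_q$. For fixed $p,q\geq 0$, the term $E^\infty_{p,q}$ vanishes in large genus.

The differential $d^1$ is $\C[U]$-linear. Let $\iota\colon E^1_{p,q}\to E^1_{p+1,q}$ insert $\eta$ as the first factor of $L^{\ot(p+1)}$. Then $\partial_1\iota=U$ and $\partial_{i+1}\iota=\iota\partial_i$, so that $d^1\iota+\iota d^1=U$. Hence, $U$ annihilates $E^2_{p,q}$. For $q<k$, this term is also finitely generated over $\C[U]$, by the induction hypothesis. It therefore vanishes in large genus.

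The differentials which reach the position $(0,k)$ from the second page on come from finitely many positions with $q<k$. So, $E^2_{0,k}=M_k/M_kR_1$ vanishes in large genus. Thus, $M_k$ is finitely generated over $R$, and then over $\C[U]$ by Theorem~\ref{finite}.
\end{proof}

\end{document}
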